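\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{definition}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Lemma}[subsection]{Lemma}
\numberwithin{equation}{subsection}
\newcommand{\sub}{\par\medskip\noindent\refstepcounter{subsection}{\bf\thesubsection}\quad}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bH}{\overline H}
\newcommand{\G}{\Gamma}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ale}{\approx_{alg}}

\begin{document}

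\title{Curves in a Jacobian: a converse to the gonality bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\sub
Let $C$ be a smooth projective complex curve of genus $g\geq 2$, let $J$ be its Jacobian, and let $W_r\subset J$ be the image of $C^r$. All cycles have rational coefficients. To a cycle $\alpha$ on $J$, Colombo and van Geemen \cite{CG} attach the vector space
$$
Z_\alpha:=\langle k_*\alpha:\;k\in\ZZ\rangle .
$$
Writing $\ale$ for algebraic equivalence, they prove that
\begin{equation}\label{cvg}
\dim\,(Z_{W_{g-r}}/\!\ale)\leq r,\qquad \dim\,(Z_C/\!\ale)\leq d-1,
\end{equation}
the first for $1\leq r\leq g-1$ and the second when $C$ has a map of degree $d$ to $\PP^1$. They ask whether the second bound is attained for $d\geq4$.

We prove a converse to their theorem: no family of curves satisfying the second inequality has more moduli than the family of $d$-gonal curves.

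\sub
A converse has to involve the field of definition. Indeed, Beilinson's conjectures predict $\dim(Z_C/\!\ale)\leq2$ for every curve over $\overline\QQ$, whatever its gonality (a remark of Moonen, see \cite{V2}).

Let $t(C)$ be the transcendence degree over $\QQ$ of the field of moduli of $C$. A very general curve in an irreducible subvariety $S\subset M_g$ has $t(C)\geq\dim S$. For $2\leq d\leq\frac{g+2}2$, the locus $M^1_{g,d}$ of curves of gonality at most $d$ is irreducible of dimension $2g+2d-5$ (see \cite{AC2}). As in \cite{CG}, we write $C_{(i)}$ for the component of $C$ on which $k_*$ acts by $k^i$.

\begin{Theorem}\label{thm}
Let $n\geq1$ and let $C$ be any curve of genus $g$ with
$$
t(C)\geq 2g+2n-4 .
$$
\begin{enumerate}
\item None of $C_{(2)},\ldots,C_{(n+1)}$ is algebraically equivalent to zero, so
$$
\dim\,(Z_C/\!\ale)\geq n .
$$
\item For $1\leq r\leq n$ one has
$$
\dim\,(Z_{W_{g-r}}/\!\ale)=r .
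$$
\item Modulo algebraic equivalence, the classes $W_{g-1},\ldots,W_{g-n}$ satisfy no polynomial relation, for the intersection product, in codimension $\leq n$.
\end{enumerate}
\end{Theorem}

(Parts 1 and 2 are derived from part 3 in \ref{deduce}. Part 3 is reduced in \ref{pull} to a statement on diagonals, whose proof ends in \ref{end}.)

The hypothesis is optimal for all $g$ and all $n\geq2$ for which it can hold, that is, for $2\leq n\leq\frac{g+1}2$. A very general $n$-gonal curve has $t(C)=2g+2n-5$, and $C_{(n+1)}\ale0$ by \cite{CG}. All three statements then fail, see \ref{four}. Combining the theorem with (\ref{cvg}) gives:

\begin{Corollary}\label{cor}
\mbox{}
\begin{enumerate}
\item For $0\leq t\leq3g-3$, the least value of $\dim(Z_C/\!\ale)$ among the curves of genus $g$ with $t(C)=t$ is $\max(1,\lfloor t/2\rfloor-g+2)$. For a very general curve the dimension is $\lfloor\frac{g+1}2\rfloor$.
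\item Let $2\leq d\leq\frac{g+2}2$. If the very general curve of an irreducible subvariety $S\subset M_g$ has $\dim(Z_C/\!\ale)\leq d-1$, then $\dim S\leq\dim M^1_{g,d}$.
\item For the same $d$, the equality $\dim(Z_C/\!\ale)=d-1$ holds for the very general curve of $M^1_{g,d}$, and for that of every irreducible divisor in $M^1_{g,d}$.
\end{enumerate}
\end{Corollary}

\sub
For a very general curve, $C_{(3)}$ is not algebraically trivial when $g\geq3$ (Ceresa \cite{C}), and $C_{(4)}$ is not when $g\geq11$ (Fakhruddin \cite{F}). Voisin \cite{V2}, using a family introduced by Ikeda \cite{I}, showed that the gonality bound is attained by very general plane curves. This gives about $\sqrt{2g}$ nonzero components for a very general curve of genus $g$. Her Conjecture 0.4 is the case $t(C)=3g-3$ of \ref{thm}.1. The same case of \ref{thm}.3 gives Polishchuk's conjecture \cite{P} on the tautological ring in codimension $\leq\frac{g+1}2$.

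For arbitrary subvarieties of $M_g$, the closest results concern $n=2$. Collino and Pirola \cite{CP} extended Ceresa's theorem to subvarieties of small codimension. Pirola and Zucconi \cite{PZ} characterized the hyperelliptic locus as the only subvariety of dimension $\geq2g-1$ on which the Ceresa cycle has torsion Abel--Jacobi image. For $i\geq4$ the Abel--Jacobi map does not detect $C_{(i)}$, by \cite{CG}.

We do not decide whether $M^1_{g,d}$ is the only $S$ of maximal dimension in \ref{cor}.2. Nor do we determine $Z_{W_{g-r}}/\!\ale$ for $r>n$.

\sub
The proof follows the strategy of Nori's connectivity theorem \cite{N}: a vanishing theorem for coherent cohomology, together with Hodge symmetry, gives one for rational cohomology. We apply it to the configuration spaces of a family of curves, using the logarithmic forms of K.~Saito \cite{S}. The coherent groups are rewritten as cohomology groups on powers of $C$, a device from the theory of syzygies \cite{G}, \cite{V1}, \cite{EL}. They are then controlled by the pencils on $C$.

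The optimal constant comes from two uses of the conormal space of the family. It bounds the dimension of the varieties of pencils (\ref{pencils}), and it kills the classes supported on the largest of them (Step 3 of \ref{coh}). The estimate in \ref{pencils} is a form of Aprodu's linear growth condition \cite{A}, and its first order part goes back to Arbarello and Cornalba \cite{AC1}.

\section{General results}

\sub\label{four}
Fix $x_0\in C$. Let $\ell$ be the class of the Poincar\'e bundle on $C\times J$ which is trivial on $x_0\times J$, and put
$$
p_j:=\tfrac1{(j+1)!}\,\pr_{J*}(\ell^{j+1})\in CH^j(J)_\QQ/\!\ale\qquad(j\geq1).
$$
We use the following results of Beauville (\cite{B}, 2.3 and 2.4). The class $p_j$ is the Fourier transform of $C_{(j+1)}$, and $k^*p_j=k^{j+1}p_j$. If the $W_{g-r}$ are viewed as the elementary symmetric functions of formal roots, then $-j!\,p_j$ is the $j$-th power sum of these roots. Newton's formulas therefore give
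\begin{equation}\label{newton}
W_{g-r}\ale\sum_\mu c_\mu\,p_\mu,\qquad p_\mu:=p_{\mu_1}\cdots p_{\mu_s},
\end{equation}
where $\mu$ runs over the partitions of $r$ and every $c_\mu$ is a nonzero rational number. Thus \ref{thm}.3 says that, for each $r\leq n$, the $p_\mu$ of codimension $r$ are linearly independent.

\begin{Proposition}\label{deduce}
Statement \ref{thm}.3 implies \ref{thm}.1 and \ref{thm}.2.
\end{Proposition}

\begin{proof}
By a Vandermonde determinant, $Z_\alpha/\!\ale$ has as a basis the nonzero components of $\alpha$ in the eigenspaces of the $k_*$. Since $p_1,\ldots,p_n$ are nonzero, so are $C_{(2)},\ldots,C_{(n+1)}$. If $\mu$ is a partition of $r$ with $s$ parts, then $k_*p_\mu=k^{2g-r-s}p_\mu$. So by (\ref{newton}), $W_{g-r}$ has exactly one nonzero component for each $s=1,\ldots,r$.
\end{proof}

\sub
Let $I_1,\ldots,I_l$ be disjoint nonempty subsets of $M=\{1,\ldots,m\}$. Define $\Delta(I_1,\ldots,I_l)\subset C^m$ by the equations $y_i=y_j$ for $i,j$ in the same $I_s$, and $y_i=x_0$ for $i$ in no $I_s$. It has dimension $l$. We call it a \emph{polydiagonal} if the $I_s$ form a partition of $M$. In section 3 we prove:

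\begin{Theorem}\label{diag}
Assume $t(C)\geq2g+2n-4$, and let $m>n$ and $l=m-n$. If a linear combination $z$ of the cycles $\Delta(I_1,\ldots,I_l)$ is algebraically equivalent to zero, then every polydiagonal has coefficient zero in $z$.
\end{Theorem}

\begin{Proposition}\label{pull}
Theorem \ref{diag} implies \ref{thm}.3.
\end{Proposition}

\begin{proof}
The hypothesis persists when $n$ is lowered, so it suffices to treat codimension $n$. Take $m=2n$. Let $\Delta_{ij}$ and $o_i$ be the divisors $y_i=y_j$ and $y_i=x_0$. Modulo $\ale$ one has
$$
o_i^2=0,\qquad\Delta_{ij}o_i=o_io_j,\qquad\Delta_{ij}^2=(2-2g)o_io_j .
$$
So the ring generated by these divisors is spanned by the $\Delta(I_1,\ldots,I_l)$, and the ideal $\mathfrak o$ generated by the $o_i$ is spanned by those which are not polydiagonals.

Let $u:C^m\to J$ send $y$ to $\cO(\sum y_i-mx_0)$. On $C\times C^m$, with first factor numbered $0$, the class $\ell$ pulls back to $\sum_i(\Delta_{0i}-o_0-o_i)$. In its $(j+1)$-st power, every monomial other than a product of distinct $\Delta_{0i}$ is a multiple of some $o_i$ with $i\geq1$. Hence
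$$
u^*p_j\equiv\sum_{|I|=j+1}\Delta_I\pmod{\mathfrak o},
$$
where $\Delta_I$ is the locus on which the $y_i$, $i\in I$, coincide.

If $I_1,\ldots,I_s$ are disjoint, then $\Delta_{I_1}\cdots\Delta_{I_s}$ is the polydiagonal whose blocks of size $>1$ are these sets. Otherwise the product lies in $\mathfrak o$, or is a polydiagonal with fewer than $s$ such blocks.

Suppose that $\sum a_\mu p_\mu=0$ is a nontrivial relation in codimension $n$. Choose $\mu$ with $a_\mu\neq0$ and with as many parts as possible. As $\sum(\mu_i+1)\leq m$, there is a polydiagonal whose blocks of size $>1$ have the sizes $\mu_i+1$. Its coefficient in the pull-back of the relation is a positive multiple of $a_\mu$. This contradicts \ref{diag}.
\end{proof}

\sub\label{cube}
We need a way to discard the classes which are pulled back from fewer factors. Let $A$ be a finite set. A \emph{cube} is a family of complexes $F(A')$, for $A'\subset A$, with compatible maps $F(A'')\to F(A')$ for $A''\subset A'$. We write $\overline F(A)$ for the total complex of
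$$
F(\emptyset)\longrightarrow\cdots\longrightarrow\bigoplus_{i\in A}F(A\setminus i)\longrightarrow F(A),
$$
with $F(A)$ in position $0$. For a cube of complexes which compute cohomology groups $H^i$, the cohomology of the total complex is denoted by $\bH^i$. If $F(A')=R^{\otimes A'}$, with maps induced by a morphism $\cO\to R$ with cone $G$, then $\overline F(A)=G^{\otimes A}$.

We also use the following standard form of the acyclicity lemma.

\begin{Lemma}\label{depth}
Let $F$ be a bounded complex of vector bundles in degrees $\geq0$ on a smooth variety, with $\cH^j(F)=0$ for $j<i$. Then each component of the support of a local section of $\cH^i(F)$ has codimension $\leq i$.
\end{Lemma}

\begin{proof}
Let $\xi$ be the generic point of such a component. The local cohomology $H^i_\xi(F_\xi)=H^0_\xi(\cH^i(F)_\xi)$ is nonzero. But the terms of $F_\xi$ are free, so they have no local cohomology in degrees below $\codim\xi$.
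\end{proof}

\section{Proof of 1.3.3}

\sub\label{spread}
It remains to prove \ref{diag}. Put $c:=3g-3-t(C)$, so that the hypothesis reads
\begin{equation}\label{hyp}
2n-1+c\leq g .
\end{equation}
The curve $C$ is defined over the algebraic closure of its field of moduli, and we may take $x_0$ rational over this field. By specialization, the relation $z\ale0$ already holds over it. Spreading out and extending scalars to $\CC$, we obtain:
\begin{itemize}
\item a smooth connected affine variety $B$ of dimension $t(C)$, and a family $X\to B$ of smooth curves of genus $g$, with a section $x_0$, whose moduli map is generically finite onto its image;
\item a smooth projective family of connected curves $\varphi:\G\to B$, with sections $\gamma_0$ and $\gamma_1$;
\item a cycle $w$ of codimension $n$ on $X_M\times_B\G$ such that
\begin{equation}\label{weq}
[z]=\gamma_1^*[w]-\gamma_0^*[w]\quad\text{in }H^{2n}(X_M,\QQ).
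\end{equation}
\end{itemize}
Here $X_A$ is the fibre power of $X$ over $B$ indexed by a finite set $A$, and $z$ now denotes the relative cycle. We are free to shrink $B$, so we assume that the Kodaira--Spencer map is everywhere injective.

From now on $C$ is the fibre over a point $b\in B$, and $K$ is its canonical class. We let
$$
Q\subset H^0(C,2K),\qquad\dim Q=c,
$$
be the annihilator of $T_bB\subset H^1(C,T_C)$. Let $C^1_e$ be the set of effective divisors $E$ of degree $e$ with $h^0(E)\geq2$, a closed subset of the symmetric power $C^{(e)}$.

\begin{Proposition}\label{pencils}
Let $b$ be general, let $e\leq g$, and let $Y$ be a component of $C^1_e$.
\begin{enumerate}
\item For some $j\geq0$, the general point of $Y$ is $E_0+x_1+\ldots+x_j$, where $|E_0|$ is a base point free pencil and the $x_i$ are general points, independent of $E_0$. One has $\deg E_0>\codim Y$.
\item $\codim Y\geq\min(n,\,g-e+1)$.
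\end{enumerate}
\end{Proposition}

\begin{proof}
The general point of $Y$ has $h^0=2$ (\cite{ACGH}, IV.1). Let $j$ be the degree of its base divisor, let $e_0=e-j$, and let $L$ be the line bundle of its moving part. Say that $L$ varies in a family of dimension $\rho$. The divisors $E_0+x_1+\ldots+x_j$, with $E_0\in|L|$ and arbitrary $x_i$, form an irreducible subset of $C^1_e$. Its closure contains $Y$ and so equals $Y$. Thus $\codim Y=e_0-\rho-1$, which proves 1.

Let $f:C\to\PP^1$ be the map defined by a general such $L$, let $R\in|K+2L|$ be its ramification divisor, and put $h=h^0(2K-R)=h^0(K-2L)$. By the base point free pencil trick, $h$ is the dimension of the kernel of the Petri map of $L$. The description of the tangent space to $W^1_{e_0}$ (\cite{ACGH}, IV.4) then gives
\begin{equation}\label{petri}
\rho\leq2e_0-g-2+h .
\end{equation}
If $h=0$, this says $\codim Y\geq g-e_0+1$ and we are done.

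Suppose $h>0$. As $b$ is general, generic smoothness of the reduced relative locus $C^1_e$ over $B$ shows that $f$ deforms along every vector of $T_bB$. So $T_bB$ lies in the kernel of
$$
H^1(T_C)\longrightarrow H^1(f^*T_{\PP^1})=H^1(T_C(R)).
$$
Dually, $H^0(2K-R)\subset Q$.

The pairs $(L,[q])$, with $L$ general in its family and $0\neq q\in H^0(2K-R)$, form a variety of dimension $\rho+h-1$ which maps to $\PP(Q)$. The fibres are finite: $R$ is contained in the divisor of $q$, and $2L\sim R-K$. Therefore $\rho+h\leq c$. Adding (\ref{petri}) gives $2\rho\leq2e_0-g-2+c$, so that
$$
2\codim Y\geq g-c\geq2n-1 .\qedhere
$$
\end{proof}

\sub
We shrink $B$ so that \ref{pencils} holds for all $b$. For a finite set $A$, let $\cE_A$ be the vector bundle on $C^A$ with fibre $H^0(C,2K+\sum_{i\in A}y_i)$ at $y$, defined as a direct image from $C\times C^A$. It contains $Q\otimes\cO$ as a subbundle. For $A'\subset A$ it contains the pull-back of $\cE_{A'}$. So the complexes $R\G(C^{A'},\wedge^a(\cE_{A'}/Q))$ form a cube, and we have groups $\bH^i(C^A,\wedge^a(\cE/Q))$. The same applies to $\wedge^e\cE$ and $\cE^{\otimes e}$.

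\begin{Proposition}\label{coh}
One has $\bH^i(C^A,\wedge^a(\cE/Q))=0$ whenever
$$
i<|A|,\qquad i\leq n,\qquad a+i\leq2n-1 .
$$
\end{Proposition}

\begin{proof}
\emph{Step 1: the groups for $\cE$.} Let $\mathbf E\subset C\times C^e$ be the universal divisor. The cone of $\cO\to R\pr_*\cO(\mathbf E)$ on $C^e$ is the complex of vector bundles
$$
G_e=\big[\,\pr_*\cO_{\mathbf E}(\mathbf E)\longrightarrow H^1(\cO_C)\otimes\cO\,\big]
$$
in degrees $0$ and $1$. At a divisor $E$ the kernel of this map is $H^0(\cO(E))/\CC$. So the map is the inclusion of a subbundle outside the inverse image $Y_e\subset C^e$ of $C^1_e$. There $G_e^{\otimes r}$ has cohomology only in degree $r$. By \ref{depth} and induction on $i$,
\begin{equation}\label{sheaves}
\cH^i(G_e^{\otimes r})=0\qquad\text{for }i<\min(r,\codim Y_e).
\end{equation}

On $C^e\times C^A$, with coordinates $x_s$ and $y_i$, consider the line bundle
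$$
(K^{\otimes2})^{\boxtimes e}\Big(\sum_{s,i}\{x_s=y_i\}\Big).
$$
By the K\"unneth formula, its derived direct image on $C^A$ is $\cE_A^{\otimes e}$, and that on $C^e$ is $(K^{\otimes2})^{\boxtimes e}\otimes(R\pr_*\cO(\mathbf E))^{\otimes A}$. Both descriptions are compatible with the maps of the cube. Hence
\begin{equation}\label{swap}
\bH^i(C^A,\cE^{\otimes e})=H^i(C^e,F_e),\qquad F_e:=(K^{\otimes2})^{\boxtimes e}\otimes G_e^{\otimes A},
\end{equation}
and $\wedge^e\cE$ corresponds to the alternating part. From (\ref{sheaves}) and \ref{pencils}.2 we get
\begin{equation}\label{first}
\bH^i(C^A,\wedge^e\cE)=0\qquad\text{if }\ i<|A|,\quad i<n,\quad e+i\leq g .
\end{equation}

\emph{Step 2: dividing by $Q$.} Exterior multiplication by $Q$ gives a finite exact Koszul complex, functorial in $A$:
$$
0\to\wedge^a(\cE/Q)\otimes\det Q\to\wedge^{a+c}\cE\to\wedge^{a+c+1}\cE\otimes Q^*\to\wedge^{a+c+2}\cE\otimes S^2Q^*\to\cdots
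$$
So our group is built from subquotients of the groups
$$
\bH^{i-s}(C^A,\wedge^{a+c+s}\cE)\otimes S^sQ^*,\qquad s\geq0 .
$$
By (\ref{hyp}) we have $a+c+i\leq g$. Thus (\ref{first}) kills all of them, except possibly when $s=0$ and $i=n$.

In that case put $e=a+c$, so that
$$
|A|>n,\qquad e\leq n-1+c\leq g-n .
$$
It remains to prove that a class $\sigma\in\bH^n(C^A,\wedge^e\cE)$ with $q\wedge\sigma=0$ for all $q\in Q$ is zero.

\emph{Step 3: the remaining case.} By \ref{pencils}.2, both $Y_e$ and $Y_{e+1}$ have codimension $\geq n$. So $F_e$ and $F_{e+1}$ have no cohomology sheaves in degrees $<n$, and $\sigma$ is an alternating global section of $\cH^n(F_e)$.

Let $\pi_s:C^{e+1}\to C^e$ omit $x_s$. The inclusion $\cO(\pi_s^*\mathbf E)\subset\cO(\mathbf E)$ gives a distinguished triangle
$$
\mathcal L[-1]\longrightarrow\pi_s^*G_e\longrightarrow G_{e+1},
$$
with $\mathcal L$ a line bundle. The fibre of $\pi_s^*G_e^{\otimes A}\to G_{e+1}^{\otimes A}$ is therefore an iterated extension of complexes
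$$
G_{e+1}^{\otimes(|A|-r)}\otimes\mathcal L^{\otimes r}[-r],\qquad1\leq r\leq|A| .
$$
By (\ref{sheaves}) these are exact in degrees $<\min(|A|,n+r)$, hence in degree $n$. So the map
\begin{equation}\label{inj}
\pi_s^*\cH^n(G_e^{\otimes A})\longrightarrow\cH^n(G_{e+1}^{\otimes A})
\end{equation}
is injective. Let $\sigma_s$ be the image of $\pi_s^*\sigma$ under (\ref{inj}), twisted by $\pi_s^*(K^{\otimes2})^{\boxtimes e}$. Under (\ref{swap}), the condition on $\sigma$ becomes
\begin{equation}\label{rel}
\sum_{s=1}^{e+1}(-1)^s\,q(x_s)\,\sigma_s=0\qquad\text{for all }q\in Q .
\end{equation}

Suppose $\sigma\neq0$, and let $Y$ be a component of its support. It lies in $Y_e$, because $n<|A|$, and it has codimension $\leq n$ by \ref{depth}. So it is a component of $Y_e$ of codimension exactly $n$. The support is stable under permutations. By \ref{pencils}.1 we may thus assume $Y=Y_0\times C^j$, where the general point of $Y_0\subset C^{e_0}$ is a divisor $E_0$ such that $|E_0|$ is a base point free pencil, and $e_0>n$. In particular
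$$
j+1=e-e_0+1\leq c .
$$

We localize (\ref{rel}) at the generic point $\xi$ of $Y_0\times C^{j+1}$. For $s\leq e_0$ we have $h^0(E_0-x_s)=1$. Adding $j+1$ general points does not increase $h^0$, since the resulting degree is $e\leq g$. So $\pi_s(\xi)\notin Y_e$, and $\sigma_s$ vanishes at $\xi$.

Only the last $j+1$ terms of (\ref{rel}) are left. The corresponding $x_s$ are independent generic points of $C$, and $\dim Q\geq j+1$. So for suitable $q_1,\ldots,q_{j+1}\in Q$ the matrix $(q_r(x_s))$ is invertible at $\xi$. It follows that $\sigma_{e+1}$ vanishes at $\xi$. As (\ref{inj}) is injective and $\pi_{e+1}$ is flat, $\sigma$ vanishes at the generic point of $Y$. This is a contradiction.
\end{proof}

\sub\label{log}
We now interpret $\cE_A/Q$ in terms of differential forms. Let $\Delta\subset X_A$ be the union of the diagonals $y_i=y_j$, and let $U_A$ be its complement.

The sheaf of vector fields on $X_A$ tangent to all diagonals is locally free, by Saito's criterion \cite{S}. Explicitly, for each group $y_1,\ldots,y_r$ of coinciding coordinates one takes the fields $\sum_iy_i^k\,\partial/\partial y_i$ with $0\leq k<r$, and one adds coordinate fields on $B$. Let $\Omega^1(\log\Delta)$ be the dual sheaf and $\Omega^a(\log\Delta)$ its exterior powers. These form a complex of meromorphic forms, compatible with pull-back along the projections $X_A\to X_{A'}$. We claim that, compatibly with these projections,
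\begin{equation}\label{fibre}
\Omega^1(\log\Delta)|_{C^A}\cong\cE_A/Q .
\end{equation}

Off the diagonals, this is the usual description of the cotangent space to the moduli of pointed curves. If $y$ is a local fibre coordinate on $X$, then $dy$ is represented by a quadratic differential $q_y$ which depends holomorphically on $y$. Up to a fixed constant, its polar part is $dx^2/(x-y)$.

Near a general point of the diagonal $y_1=y_2$, a basis of $\Omega^1(\log\Delta)$ is obtained from the coordinate basis of $\Omega^1$ on replacing $dy_2$ by $d\log(y_1-y_2)$. This form corresponds to $(q_{y_1}-q_{y_2})/(y_1-y_2)$. The latter extends to a section of $\cE_A$ whose value for $y_1=y_2$ has a double pole. So a basis goes to a basis. The isomorphism thus extends in codimension one, and hence everywhere.

Since $B$ is affine, base change and \ref{coh} now give
\begin{equation}\label{glob}
\bH^i(X_A,\Omega^a(\log\Delta))=0\qquad\text{if }\ i<|A|,\quad i\leq n,\quad a+i\leq2n-1 .
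\end{equation}
The same holds after tensoring with a vector bundle on $B$.

\begin{Proposition}\label{nori}
Let $\nu$ be an integer with $\nu\leq n$ and $\nu<|A|$. Then:
\begin{enumerate}
\item $\bH^{2\nu-1}(U_A,\QQ)=0$.
\item The map $\varphi^*:\bH^{2\nu}(U_A,\QQ)\to\bH^{2\nu}(U_A\times_B\G,\QQ)$ is surjective.
\end{enumerate}
\end{Proposition}

\begin{proof}
The groups $\bH^j(U_A)$ come from a diagram of smooth varieties, so they carry functorial mixed Hodge structures \cite{D}. Their weights are $\geq j$, since they are built from subquotients of the $H^{j+|A\setminus A'|}(U_{A'})$. We first show that
\begin{equation}\label{hodge}
F^\nu\bH^j(U_A,\CC)\ \subset\ \operatorname{im}\Big(\bH^j(X_A,\Omega^{\geq\nu}(\log\Delta))\to\bH^j(U_A,\CC)\Big).
\end{equation}

Let $\beta:X[A]\to X_A$ be the relative Fulton--MacPherson space \cite{FM}. It is the closure of $U_A$ in the product of the blow-ups of $X_A$ along all the $\Delta_I$. It is smooth, its boundary $\partial$ has simple normal crossings, and the projections extend to maps $X[A]\to X[A']$. By induction on $|A'|$ and resolution of singularities, we extend this diagram to one of normal crossing compactifications of the $U_{A'}$. These compute the Hodge filtration. So $F^\nu$ lies in the image of $\bH^j(X[A],\Omega^{\geq\nu}(\log\partial))$.

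The flow of a local vector field tangent to the diagonals preserves all the $\Delta_I$. The field therefore lifts to a field on $X[A]$ tangent to $\partial$. Dually, we have an inclusion
$$
\Omega^\bullet(\log\partial)\subset\beta^*\Omega^\bullet(\log\Delta)
$$
of complexes of meromorphic forms. Since $R\beta_*\cO=\cO$, the complexes $\beta^*\Omega^{\geq\nu}(\log\Delta)$ and $\Omega^{\geq\nu}(\log\Delta)$ have the same hypercohomology. All this is compatible with the projections, and (\ref{hodge}) follows. The argument applies equally to the family pulled back to $\G$.

By (\ref{glob}), $\bH^{2\nu-1-a}(X_A,\Omega^a(\log\Delta))=0$ for all $a\geq\nu$. So $F^\nu\bH^{2\nu-1}(U_A)=0$. By Hodge symmetry, a mixed Hodge structure with $F^\nu=0$ has weights $\leq2\nu-2$. This proves 1.

For 2, abbreviate $\Omega^a(\log\Delta)$ on $X_A$ to $\Omega^a$. The corresponding sheaf on $X_A\times_B\G$ is an extension of $\Omega^{a-1}\boxtimes\omega_{\G/B}$ by the pull-back of $\Omega^a$. The cone of the map from $\Omega^a$ to the derived direct image of this sheaf is thus built from
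$$
\Omega^a\otimes R^1\varphi_*\cO\,[-1],\qquad\Omega^{a-1}\otimes\varphi_*\omega_{\G/B},\qquad\Omega^{a-1}[-1].
$$
For $a\geq\nu$, each of these has $\bH^{2\nu-a}=0$ by (\ref{glob}). Hence $\varphi^*$ is surjective on $\bH^{2\nu}(\Omega^{\geq\nu}(\log\Delta))$. By (\ref{hodge}) over $\G$, the cokernel of the map in 2 has $F^\nu=0$. Its weights are $\geq2\nu$, so it is zero.
\end{proof}

\sub\label{end}
We can now prove \ref{diag}. Let $\pi:X_M\to B$ be the projection. Lemma \ref{chains} provides a distinguished triangle
$$
\cN\longrightarrow R\pi_*\QQ\longrightarrow\cR
$$
of complexes of sheaves on $B$, and morphisms $\lambda_P:\cN\to\QQ[-2n]$ indexed by the partitions $P$ of $M$ into $l$ blocks. By \ref{chains}.2, the class $[z]$ has a lift $\tilde z\in H^{2n}(B,\cN)$ such that $\lambda_P(\tilde z)\in H^0(B,\QQ)=\QQ$ is the coefficient in $z$ of the polydiagonal of $P$.

By \ref{chains}.1, the complex $\cR$ is built from complexes $\overline\cU(A)[-2(m-f-|A|)]$ with $f<l$ and $f+|A|\leq m$. The cohomology of such a complex in degree $2n$ is $\bH^{2\nu}(U_A)$, where
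$$
\nu=|A|+f-l,\qquad\text{so that}\quad\nu<|A|\quad\text{and}\quad\nu\leq n .
$$
By smooth base change, the cohomology of its pull-back to $\G$ is $\bH^{2\nu}(U_A\times_B\G)$. So \ref{nori} applies to every piece of $\cR$.

First, \ref{nori}.1 gives $H^{2n-1}(B,\cR)=0$. Hence $\tilde z$ is the only lift of $[z]$.

Next, for any complex $\mathcal G$ on $B$ we have
$$
H^*(\G,\varphi^*\mathcal G)=\operatorname{im}\varphi^*\oplus\ker\gamma_0^* .
$$
So $\ker\gamma_0^*$ is a cohomological functor of $\mathcal G$. By \ref{nori}.2 it vanishes in degree $2n$ on the pieces of $\cR$, and hence on $\cR$. The class
$$
[w]-\varphi^*\gamma_0^*[w]\in H^{2n}(\G,\varphi^*R\pi_*\QQ)
$$
lies in $\ker\gamma_0^*$. It therefore maps to zero in $H^{2n}(\G,\varphi^*\cR)$, and lifts to some $v\in H^{2n}(\G,\varphi^*\cN)$. By (\ref{weq}), $\gamma_1^*v-\gamma_0^*v$ is a lift of $[z]$, so it equals $\tilde z$.

Finally, $\lambda_P(v)\in H^0(\G,\QQ)$ is a constant, because $\G$ is connected. Thus
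$$
\lambda_P(\tilde z)=\gamma_1^*\lambda_P(v)-\gamma_0^*\lambda_P(v)=0 .
$$
This proves \ref{diag}, and with it Theorem \ref{thm}. \qed

\section{Appendix}

\sub
Here we construct the triangle used in \ref{end}. The construction is topological and applies to any smooth projective family of curves $X\to B$ with a section $x_0$.

We use subanalytic chains with rational coefficients and closed supports, graded by real codimension (\cite{KS}, 9.2). On a complex manifold they form a soft resolution of $\QQ$. Those supported in a closed analytic subset compute the cohomology with supports in that subset.

Let $\cK(A)$ be the direct image on $B$ of the complex of chains on $X_A$. Let $\cU(A)$ be its quotient by the chains supported in $\Delta$. These complexes represent the derived direct images of $\QQ$ from $X_A$ and from $U_A$. For $A'\subset A$, pull-back is represented by taking the inverse image of a chain. We call this inverse image the \emph{cylinder} over the chain. In this way $\cK$ and $\cU$ become cubes. Let $N^f\cU(A)$ be the sum of the images of the $\cU(A')$ with $|A\setminus A'|\geq f$.

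\begin{Lemma}\label{slice}
The complex $N^f\cU(A)/N^{f+1}\cU(A)$ is quasi-isomorphic to the direct sum of the $\overline\cU(A')$ with $A'\subset A$ and $|A\setminus A'|=f$.
\end{Lemma}

\begin{proof}
It suffices to check two statements, in each degree and on each stalk:
\begin{itemize}
\item[(a)] the sequence in \ref{cube} for $\cU$ and $A'$ is a resolution of $\cU(A')/N^1$;
\item[(b)] the surjection $\bigoplus_{|A\setminus A'|=f}\cU(A')/N^1\to N^f\cU(A)/N^{f+1}$ is injective.
\end{itemize}
A chain is uniquely the sum of a chain supported in $\Delta$ and a chain with no top-dimensional piece in $\Delta$. Cylinders respect this decomposition. So in each degree $\cU$ is a direct summand of the cube $\cK$, and we may check (a) and (b) for $\cK$.

Choose local sections $\tau_i$ of $X\to B$, for $i\in A$. Consider the chains which, together with their boundaries, meet all the submanifolds $\{y_i=\tau_i,\ i\in I\}$ in at most the expected dimension. They form a subcube $\cK_\tau$. Take the $\tau_i$ constant in a local chart. By Sard's theorem, any finite set of chains lies in $\cK_\tau$ for almost all $\tau$. So it suffices to check (a) and (b) for $\cK_\tau$.

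On $\cK_\tau(A)$, let $\varepsilon_i$ send a chain to the cylinder over its intersection with $y_i=\tau_i$. The $\varepsilon_i$ are commuting idempotents, and $\cK_\tau(A')$ is identified with the subspace fixed by all $\varepsilon_i$ with $i\notin A'$. Decomposing into joint eigenspaces gives
$$
\cK_\tau(A')=\bigoplus_{A''\subset A'}V_{A''},
$$
with the maps of the cube being the inclusions. For a cube of this form (a) and (b) are clear.
\end{proof}

\begin{Lemma}\label{chains}
Let $|M|=m=n+l$ with $l\geq1$. There is a subcomplex $\cN\subset\cK(M)$, and for each partition $P$ of $M$ into $l$ blocks a morphism $\lambda_P:\cN\to\cK(\emptyset)[-2n]\simeq\QQ[-2n]$, with the following properties.
\begin{enumerate}
\item Up to quasi-isomorphism, $\cR:=\cK(M)/\cN$ is a finite iterated extension of complexes $\overline\cU(A)[-2(m-f-|A|)]$ with $0\leq f<l$ and $f+|A|\leq m$.
\item The relative cycles $\Delta(I_1,\ldots,I_l)$ are closed global sections of $\cN$. The value of $\lambda_P$ on such a cycle is $1$ if $P=\{I_1,\ldots,I_l\}$, and $0$ otherwise.
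\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\cN$ be spanned by the fibre products over $B$
\begin{equation}\label{gen}
D_{I_1}\times\cdots\times D_{I_l}\times\alpha .
\end{equation}
Here the $I_s\subset M$ are disjoint and nonempty, $D_I\cong X$ is the small diagonal of $X_I$, and $\alpha$ is a local section of $\cK(M\setminus\bigcup I_s)$. The boundary of such a chain is obtained by taking the boundary of $\alpha$, so $\cN$ is a subcomplex.

Identify a partition $P$ of $M$ with its set of blocks, so that its polydiagonal is $X_P$. Sort the pieces of a chain by the smallest polydiagonal containing them. This gives a decomposition of graded sheaves
$$
\cK(M)=\bigoplus_P\cU(P)[-2(m-|P|)].
$$
Decomposing $\alpha$ in (\ref{gen}) in the same way, we find
$$
\cN=\bigoplus_PN^l\cU(P)[-2(m-|P|)].
$$
The sums over $|P|\leq r$ are subcomplexes, since they consist of the chains supported in a closed set. They induce a filtration of $\cR$ whose graded pieces are direct sums of the complexes $(\cU(P)/N^l)[-2(m-|P|)]$. Now 1 follows from \ref{slice}.

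If $|P|=l$, then $N^l\cU(P)=\cK(\emptyset)$ is a subcomplex of $\cN$, after the shift by $2n$. The sum of the terms of $\cN$ with $|P|>l$ is also a subcomplex, as it is spanned by the chains (\ref{gen}) with $\bigcup I_s\neq M$. So for $|P|=l$ the projection $\lambda_P$ onto the term $P$ is a morphism of complexes. Finally, $\Delta(I_1,\ldots,I_l)$ is the chain (\ref{gen}) in which $\alpha$ is the section $(x_0,\ldots,x_0)$, or $B$ itself when $\bigcup I_s=M$. This gives 2.
\end{proof}

\end{document}
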